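\documentclass[11pt]{amsart}
\usepackage[margin=3cm]{geometry}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem*{main}{Theorem}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{question}[theorem]{Question}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\T}{\mathcal T}
\newcommand{\U}{\mathcal U}
\newcommand{\HH}{\mathbb H}
\newcommand{\CC}{\mathbb C}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\WP}{\mathrm{WP}}
\newcommand{\eps}{\epsilon}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\begin{document}
\title{Surfaces do not efficiently bound handlebodies}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Every closed orientable surface bounds a handlebody. We show that a surface made of $n$ triangles may need on the order of $n\log n$ tetrahedra in every handlebody it bounds, and that this order is sharp. The lower bound comes from Riemann surfaces of genus $g$ all of whose Schottky uniformizations have renormalized volume at least $cg\log g$. These surfaces disprove a conjecture attributed to Maldacena.

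The proof turns hyperbolic volume into short paths in Teichm\"uller space, with constants independent of the genus. It also removes the genus from Brock's theorem: for every pseudo-Anosov map $\psi$ of a closed surface, with mapping torus $M_\psi$,
\[
\|\psi\|_{\WP}\le C\vol(M_\psi)
\]
for an absolute constant $C$. For the pants graph the constant is polynomial in the genus.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

A manifold that bounds can be filled in many ways, and Gromov suggested that some filling should be only linearly larger than the manifold itself \cite{Gromov}. Costantino and Thurston \cite{CT} proved a quadratic bound for triangulated 3-manifolds. The exponent has since been lowered to any number greater than one \cite{CDMW,MW}, while the linear problem remains open; see \cite{Lim} for a recent account.

The fillings in \cite{CT} are special. They collapse onto a spine of codimension two, called a shadow. The model for that construction is the case of a surface, where a filling with a spine of codimension two is a handlebody.

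\begin{question}\label{q:main}
Can a filling with a spine of codimension two always be chosen of linear size?
\end{question}

We answer this question for surfaces. As usual, a triangulation may have arbitrary affine identifications of faces.

\begin{definition}
The \emph{handlebody filling function} $G_{\mathrm{hb}}(n)$ is the least number with the following property. Every connected closed orientable surface, triangulated with at most $n$ triangles, is the boundary of a triangulated handlebody with at most $G_{\mathrm{hb}}(n)$ tetrahedra.
\end{definition}

\begin{main}[Proposition \ref{p:upper} and Theorem \ref{t:lower}]
There are constants $c,C>0$ such that, for $n\ge2$,
\[
cn\log n\le G_{\mathrm{hb}}(n)\le Cn\log n .
\]
\end{main}

The new part is the lower bound. The surfaces that attain it have bounded valence, and no restriction is placed on the triangulation of the handlebody. It follows from a statement in hyperbolic geometry. A \emph{Schottky filling} of a Riemann surface $X$ is a convex cocompact hyperbolic handlebody with conformal boundary $X$. Its renormalized volume $V_R$ is recalled in Section~\ref{s:volume}.

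\begin{main}[Theorem \ref{t:schottky}]
Fix a hyperbolic surface of genus two. There is $c>0$ such that, for large $g$, all but a fraction $g^{-g/2}$ of its connected covers of genus $g$ satisfy
\[
V_R\ge cg\log g
\]
for every one of their Schottky fillings.
\end{main}

A conjecture attributed to Maldacena predicts that every closed Riemann surface of genus at least two has a Schottky filling with $V_R<0$; see \cite{CGS}. It therefore fails in every sufficiently large genus.

Our main tool also addresses a second problem raised in \cite{CT}. Brock \cite{Brock1,Brock2} showed that the volume of the mapping torus $M_\psi$ of a pseudo-Anosov map $\psi$ is comparable to its translation distance, both in the Weil--Petersson metric and in the pants graph. Paths in the pants graph give shadows, so fibered manifolds have shadows of size linear in the volume. Costantino and Thurston point out that there is no control on how the constant depends on the genus. Write $V_C(X,Y)$ for the volume of the convex core of the quasi-Fuchsian manifold with conformal boundary $X\sqcup\bar Y$.

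\begin{main}[Theorem \ref{t:brock} and Corollary \ref{c:pants}]
There are an absolute constant $C$ and a polynomial $p$ such that, on a closed surface of any genus $g\ge2$,
\[
d_{\WP}(X,Y)\le C\bigl(V_C(X,Y)+g\bigr),
\]
and every pseudo-Anosov map $\psi$ satisfies
\[
\|\psi\|_{\WP}\le C\vol(M_\psi),\qquad
\|\psi\|_{\mathrm{Pants}}\le p(g)\vol(M_\psi).
\]
\end{main}

The coefficient of $V_C$ in the first inequality cannot tend to zero with the genus (Remark~\ref{r:sharp}).

\subsection{Plan of the paper}
Section~\ref{s:sketch} outlines the argument and is not needed later. Section~\ref{s:l1} introduces an $L^1$ metric on Teichm\"uller space and compares it with the Weil--Petersson and pants metrics. Section~\ref{s:volume} collects the facts we need about renormalized volume. Section~\ref{s:descent} contains the main tool, a construction of paths whose length is bounded by the volume they remove. The upper bounds follow in Section~\ref{s:upper}. Section~\ref{s:cut} controls the effect of cutting a handlebody along a disk, and Section~\ref{s:lower} proves the lower bounds.

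\subsection{Related questions}
We do not decide whether 3-manifolds bound 4-manifolds of linear size, or whether shadow complexity is linear in the Gromov norm. We also do not disprove Gromov's conjecture for surfaces, which allows arbitrary 3-manifolds as fillings. Our argument shrinks a filling from its boundary, and it stops if the boundary becomes totally geodesic. This cannot happen in a handlebody.

\subsection{Previous work}
The opposite inequality in Brock's theorem, $\vol(M_\psi)\le C\sqrt g\,\|\psi\|_{\WP}$, is due to Kojima and McShane \cite{KM} and to Brock and Bromberg \cite{BB}, following Schlenker \cite{Schlenker}.

In our direction, the closest work is that of Bridgeman, Brock and Bromberg \cite{BBB1,BBB2}. They had the idea of bounding distance by descending along the renormalized volume, using the Ahlfors--Weill theorem to exclude critical points and a surgery to get past noded surfaces. They descend in the Weil--Petersson metric, and their constant depends on the surface. Aougab, Taylor and Webb \cite{ATW} obtained explicit constants which grow superexponentially with the genus. Our uniformity comes from descending in the $L^1$ metric, and from an argument at noded surfaces which gives a definite slope however small the gain. The divergence of $V_R$ at a short compressible curve was studied by Schlenker and Witten \cite{SW}; we need a version whose error is independent of the genus.

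The comparison between roughly $g^{2g}$ surfaces and roughly $g^g$ trivalent graphs was used by Guth, Parlier and Young \cite{GPY} to show that random surfaces have no short pants decomposition. We count sequences of local moves by the method of Sleator, Tarjan and Thurston \cite{STT}, which Rafi and Tao \cite{RT} applied to moduli space.

\section{Handlebodies from local moves}\label{s:sketch}

Put a net of unit mesh on a hyperbolic surface of genus $g$. About $g^{2g}$ graphs arise in this way. Suppose the surface bounds a handlebody of volume $V$. We deform the surface so as to decrease the volume. Whenever the boundary of a disk becomes short, we cut along it and record the cut by an edge. In the end only a graph of rank at most $g$ remains, and there are about $g^g$ of those.

If each unit of volume pays for a bounded number of local changes to the net, then the surface can be recovered from the final graph in at most $C^{V+g}$ ways. For most surfaces this forces $V\ge cg\log g$. All constants must be independent of $g$. We therefore need a metric on Teichm\"uller space that adds up the changes made in different places, and the error at each cut must be $O(1)$ rather than $O(g)$.

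\section{The $L^1$ metric}\label{s:l1}

Fix a closed hyperbolic surface $X_0$ of genus two, and a number $\eps<1/100$ smaller than half its systole. The letters $c,C$ denote positive constants that depend on nothing else, unless we say otherwise.

\subsection{Definitions}
Let $\T$ be the Teichm\"uller space of a closed surface $S$ of genus $g\ge2$. Its Weil--Petersson completion $\overline\T$ is the space of marked noded surfaces. This space is CAT(0), contains $\T$ as a convex subset, and induces the Weil--Petersson metric on each stratum \cite{Wolpert}.

We write $h$ for the hyperbolic metric and $\iota$ for its injectivity radius. A simple closed geodesic $\gamma$ of length $\ell<1/2$ has a standard embedded collar, whose boundary circles have length at least $2$. Let $A_\gamma$ be the smaller annulus formed by the equidistant circles of length at most $1/2$. It is conformally a flat cylinder of circumference $1$ and height
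\[
m(\ell)=\tfrac2\ell\arccos(2\ell)=\tfrac\pi\ell+O(1).
\]
The height of such a cylinder is its modulus. Disjoint annuli homotopic to $\gamma$ have total modulus at most $\pi/\ell$.

\begin{definition}
The \emph{$L^1$ norm} of a tangent vector to $\T$ is $\|\mu\|_1=\int|\mu|\,dA$, where $\mu$ is its harmonic Beltrami differential. The resulting distance is $d_1$.
\end{definition}

Unless specified, lengths of paths are $L^1$ lengths. The projection onto harmonic differentials is self-adjoint and has norm at most $3$ on $L^\infty$, hence also on $L^1$. So any representative can be used for upper bounds. By the Cauchy--Schwarz inequality, $d_1\le C\sqrt g\,d_{\WP}$.

We represent a path by hyperbolic metrics $h_t$ on $S$ whose derivative is the trace-free tensor given by the harmonic differential $\mu_t$. The area form is then constant. The mean value inequality gives, for $0<r\le1$,
\begin{equation}\label{e:local}
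|\nabla^j\dot h|(x)\le C_{j,r}\int_{B(x,r)}|\mu|\,dA\qquad\text{if }\iota(x)\ge r.
\end{equation}

\begin{lemma}\label{l:limit}
A path $[0,1)\to\T$ of finite length converges in $\overline\T$.
\end{lemma}

\begin{proof}
Fix a small $r$ and take $t_0$ close to $1$. By \eqref{e:local}, on the $r$-thick part of $h_{t_0}$ the later metrics stay $2$-bi-Lipschitz to $h_{t_0}$ and converge uniformly. The rest of the surface consists of annuli. Their cores stay shorter than $Cr$, and all other simple closed geodesics stay longer than $cr$. As $r$ runs through a rapidly decreasing sequence, the set of cores can therefore only shrink, and it stabilizes to a multicurve $\Gamma$. The lengths of the curves in $\Gamma$ tend to zero, and the metrics converge on an exhaustion of the complement. This is convergence to a surface noded along $\Gamma$.
\end{proof}

\subsection{Comparison with other metrics}

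\begin{prop}\label{p:wp}
For all $X,Y\in\T$ we have $d_{\WP}(X,Y)\le C(d_1(X,Y)+g)$.
\end{prop}

\begin{proof}
Take a path $h_t$ of length $L$. Call a curve \emph{pinched} from the moment its length is at most $1/20$ until it next reaches $1/10$. Between these two values, $|\dot\ell_\gamma|\le C\int_{A_\gamma}|\mu|\,dA$ by \eqref{e:local}. The collars are disjoint, so the set of pinched curves changes at most $C(L+g)$ times.

Let $Z_t\in\overline\T$ be obtained by replacing $A_\gamma$, for each pinched $\gamma$, with two half-infinite flat cylinders glued isometrically along their boundaries.

Pinching one more curve amounts to letting the height $T$ of a cylinder go to infinity. If we stretch its middle third, the Beltrami differential has size $O(1/T)$ on a set of hyperbolic area $O(1/T)$. The Weil--Petersson speed is thus $O(T^{-3/2})$, which is integrable. So each jump of $Z_t$ has bounded size, and the ends of the path $Z_t$ are within $Cg$ of $X$ and $Y$.

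Between jumps, let $S_t$ be the complement of the pinched collars. It lies in the $c$-thick part. Each of its boundary circles is the level curve of $\iota$ of length $1/2$. This circle and its arclength depend smoothly on the metric nearby, uniformly in the length of the core. After an isotopy supported near these circles, we may assume that $S_t$ and the arclength on $\partial S_t$ do not depend on $t$. By \eqref{e:local}, the velocity of $Z_t$ is then represented by a Beltrami differential supported in $S_t$ whose supremum and $L^1$ norm are both at most $C\|\mu_t\|_1$. On $S_t$ the hyperbolic metric of $Z_t$ is at most $Ch_t$, by the Schwarz lemma. Hence the Weil--Petersson speed of $Z_t$ is at most $C\|\mu_t\|_1$.
\end{proof}

Each $X\in\T$ has a pants decomposition $P_X$ by geodesics of length at most $26(g-1)$ that includes every closed geodesic shorter than $1$ \cite[Theorem 5.2.3]{Buser}.

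\begin{prop}\label{p:pants}
There is a polynomial $p$ such that, for any such choices, the distance from $P_X$ to $P_Y$ in the pants graph is at most $p(g)(d_1(X,Y)+1)$.
\end{prop}

\begin{proof}
The curves of $P_X$ of length at least $1$ lie in the $c$-thick part. So if $d_1(X,Y)$ is less than a small constant, all curves of $P_X$ have length $O(g)$ on $Y$, by \eqref{e:local}. The collar lemma then gives $i(P_X,P_Y)\le e^{Cg}$. Lackenby and Yazdi \cite{LY} proved that the distance between two pants decompositions $P,P'$ is at most a polynomial in $g$ times $\log(i(P,P')+2)$. The general case follows by subdividing a path.
\end{proof}

\section{Renormalized volume}\label{s:volume}

Let $N$ be a handlebody or $S\times[0,1]$. A conformal structure on $\partial N$ determines a convex cocompact hyperbolic structure on the interior of $N$, and with it a projective structure on $\partial N$. A \emph{meridian} is an essential simple closed curve in $\partial N$ that bounds a disk in $N$.

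\subsection{Standard facts}
Let $\rho$ be a smooth conformal metric on $\partial N$, with curvature $\kappa_\rho$. For large $t$, the Epstein surface of $e^{2t}\rho$ bounds a compact convex set $B_t\subset N$. This surface depends only locally on $\rho$ and the projective structure. The size of $t$ required depends only on bounds for $\kappa_\rho$ and for the Schwarzian tensor of $\rho$ relative to the projective structure. If $H$ is the mean curvature of $\partial B_t$, then
\[
W(N,\rho)=\vol(B_t)-\tfrac12\int_{\partial B_t}H\,dA+\pi t\chi(\partial N)
\]
does not depend on $t$. The \emph{renormalized volume} $V_R$ is its value at the hyperbolic metric. For this and the following facts see \cite{KS,Schlenker,BBB1}.

\begin{enumerate}
\item[(V1)] $W(N,e^{2u}\rho)-W(N,\rho)=-\frac14\int(|\nabla u|^2+2\kappa_\rho u)\,dA_\rho$.
\item[(V2)] The derivative of $W$ along a family of metrics is the integral of a universal local expression in $\rho$, $\dot\rho$ and the Schwarzian tensor. Suppose the metrics have a fixed constant curvature near the support of $\dot\rho$. Let $\phi$ be the Schwarzian derivative of the developing map, taken in the projective charts of that constant curvature metric, and let $\mu$ be the Beltrami differential of $\dot\rho$. Then $\dot W$ is a universal nonzero multiple of $\re\int\phi\mu$.
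\item[(V3)] For quasi-Fuchsian manifolds, $V_C-Cg\le V_R\le V_C$.
\end{enumerate}

We use one special case of (V2) repeatedly. If a cylinder with flat coordinate $\zeta\in\CC/\ZZ$ has its height $T$ increased, then
\begin{equation}\label{e:stretch}
\frac{dW}{dT}=-\frac12\re\int_0^1\frac{\phi}{d\zeta^2}(\zeta_0+x)\,dx .
\end{equation}
The constant can be read off from a solid torus with flat boundary, meridian of length $1$ and height $T$. There $\phi=2\pi^2d\zeta^2$ and the core geodesic has length $2\pi T$. A direct computation on a tube gives
\begin{equation}\label{e:torus}
W=-\tfrac\pi2\cdot2\pi T=-\pi^2T.
\end{equation}

For the hyperbolic metric, $\|\phi\|_\infty$ denotes the supremum of the pointwise norm of $\phi$. The Ahlfors--Weill theorem \cite{Lehto} says that if $\|\phi\|_\infty<1/2$, then the developing map is injective and has an equivariant quasiconformal extension to the sphere, with Beltrami coefficient at most $2\|\phi\|_\infty$.

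\begin{lemma}\label{l:bounded}
Suppose that no meridian is shorter than $\eps$. Then $\|\phi\|_\infty\le C$. Moreover, there is a compact convex $B\subset N$, homeomorphic to $N$, whose boundary is $C$-bi-Lipschitz to $(\partial N,h)$ and which satisfies $|V_R-\vol(B)|\le Cg$. In particular $V_R\ge-Cg$.
\end{lemma}

\begin{proof}
A short essential loop in $\partial N$ is homotopic to a power of a short simple geodesic. If it is trivial in $N$, that geodesic is a meridian. So the developing map is injective on disks of radius $c$ in the universal cover, and the Kraus--Nehari bound \cite{Lehto} gives $\|\phi\|_\infty\le C$. We may therefore take $B=B_t$ for an absolute $t$. Epstein's formulas express the metric and shape operator of $\partial B_t$ pointwise in terms of $h$, $\phi$ and $t$ \cite[Section 3]{BBB1}, and the remaining claims follow.
\end{proof}

\subsection{Long cylinders}

\begin{lemma}\label{l:cyl}
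Let $A=\{0<\im\zeta<T\}/\ZZ$ be conformally embedded in $\partial N$, with essential core and $T\ge2$. Let $y$ be the flat distance to $\partial A$. After a M\"obius transformation the developing map is $e^{\lambda F}$, where $F(\zeta+1)=F(\zeta)+1$. If the core is a meridian then $\lambda=2\pi i$. Otherwise we may take $\re\lambda>0$, and then
\[
\im(2\pi i/\lambda)\ge T.
\]
For $y\ge1$ we have $F'=1+O(e^{-2\pi y})$, and the Schwarzian derivative in the coordinate $\zeta$ is $-\lambda^2/2+O(e^{-2\pi y})$.
\end{lemma}

\begin{proof}
In the first case $A$ develops to an embedded annulus, which we arrange to separate $0$ from $\infty$. In the second the core has loxodromic holonomy, and we put its fixed points at $0$ and $\infty$. Then $F$ embeds $A$ in the torus $\CC/(\ZZ+\frac{2\pi i}\lambda\ZZ)$, and Gr\"otzsch's inequality gives the bound on $\lambda$.

In both cases $F$ embeds $A$ in $\CC/\ZZ$. By Koebe's theorem $F'$ is bounded where $y\ge1/2$. It is periodic with mean $1$, so its Fourier expansion gives the estimates.
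\end{proof}

The same argument applies to the Fuchsian uniformization, with the geodesic length $\ell$ in place of $\lambda$. Thus, for the hyperbolic metric,
\begin{equation}\label{e:collar}
\phi=\Bigl(\frac{\ell^2-\lambda^2}2+O(e^{-2\pi y})\Bigr)d\zeta^2 .
\end{equation}

\section{Paths from volume}\label{s:descent}

The following theorem is the main tool of the paper.

\begin{theorem}\label{t:descent}
There is a constant $C$, independent of the genus, with the following properties.
\begin{enumerate}
\item[(a)] Let $N$ be a handlebody, and suppose that every meridian on $X=\partial N$ is longer than $2\eps$. Then $X$ is joined to a surface $X'$, whose shortest meridian has length in $(\eps,2\eps]$, by a path of length at most $C(V_R(X)-V_R(X'))+1$.
\item[(b)] For all $X,Y\in\T$ we have $d_1(X,Y)\le C(V_C(X,Y)+g)$.
\end{enumerate}
\end{theorem}

We prove both parts together. In case (b) we fix $Y$, regard $V_R$ as a function of $X$, and consider $\phi$ only on $X$. There are four steps.
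\begin{enumerate}
\item Descend to a surface $Z$, possibly noded, from which there is no further efficient descent.
\item Show that the Schwarzian derivative is small on $Z$.
\item Find a node whose collar fills almost all of its quotient torus.
\item Open this node, and find that the volume decreases at a definite rate.
\end{enumerate}

\subsection{The end of the descent}
Let $\U\subset\T$ be the component containing $X$ of the set where all meridians are longer than $\eps$. In case (b), $\U=\T$. Let $d$ be the $L^1$ path metric on $\U$. By Lemma~\ref{l:bounded} and (V2), $V_R$ is Lipschitz and bounded below on $\U$, so it extends to the completion.

Let $\eta>0$ be a small absolute constant, to be determined in Steps 2 and 4. Ekeland's principle \cite{Ekeland} gives a point $z$ of the completion such that
\begin{equation}\label{e:ekeland}
\eta\,d(X,z)\le V_R(X)-V_R(z),\qquad
V_R(z')\ge V_R(z)-\eta\,d(z,z')\quad\text{for all }z'.
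\end{equation}
If $z$ is a limit of surfaces having a meridian of length at most $2\eps$, then (a) follows. Assume from now on that it is not.

The point $z$ is the end of a path of finite length in $\U$. By Lemma~\ref{l:limit} this path converges to some $Z\in\overline\T$. Let $\Gamma$ be the set of nodes of $Z$, which may be empty. No node is a meridian, and all points of $\T$ near $Z$ lie in $\U$. Any two of them are joined by a short Weil--Petersson geodesic. Hence every sequence in $\T$ converging to $Z$ converges to $z$ in the metric $d$.

Choose cusp neighborhoods on the two sides of each node, each conformally a half-infinite cylinder of circumference $1$. For $\omega\in\HH^\Gamma$, where $\HH$ is the upper half-plane, replace the pair at $\gamma$ by a cylinder of height $\im\omega_\gamma$ and twist $\re\omega_\gamma$. This gives a holomorphic family $X(\omega)$ in $\T$. For a fixed vector $s$ with positive entries, $X(its)\to Z$ as $t\to\infty$, and
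\[
\ell_\gamma\sim\frac{\pi}{ts_\gamma}.
\]
Put $X_t=X(it,\dots,it)$; if $\Gamma$ is empty, put $X_t=Z$. Along a sequence of $t$ tending to infinity, the bounded differentials $\phi_t$ converge, locally uniformly away from the nodes, to a differential $\phi_Z$.

\subsection{The Schwarzian derivative is small}
We claim that $\|\phi_Z\|_\infty\le1/4$. Otherwise choose a smooth Beltrami differential $\mu$, supported near a point where $|\phi_Z|>1/4$, with $\int|\mu|\,dA=1$ on $Z$ and with suitable argument. By (V2), the derivative of $V_R$ at $X_t$ in the direction $\mu$ is at most $-c$ for large $t$ in our sequence.

Deform $X_t$ by $a\mu$ for $0\le a\le a_0$. Normalized quasiconformal maps converge uniformly to the identity as their Beltrami coefficients tend to zero. So for some $a_0>0$ independent of $t$, the speed of this path stays below $C$ and the derivative of $V_R$ stays below $-c/2$. Letting $t\to\infty$ contradicts \eqref{e:ekeland}, provided $\eta$ is small.

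Suppose now that $\Gamma$ is empty, and apply the Ahlfors--Weill theorem. In case (a), the developing map is injective, which is impossible since there are meridians. In case (b), $Z$ is at bounded Teichm\"uller distance from $Y$, so $d_1(Z,Y)\le Cg$. Then (b) follows from \eqref{e:ekeland}, (V3) and the bound $V_R(Z)\ge-Cg$.

It remains to rule out $\Gamma\ne\emptyset$.

\subsection{A node that fills its torus}
For $\gamma\in\Gamma$, let $\lambda_\gamma(\omega)$ be given by Lemma~\ref{l:cyl}, and set $\tau_\gamma=2\pi i/\lambda_\gamma$. The holonomy depends holomorphically on the conformal boundary. So $\tau_\gamma-\omega_\gamma$ is a holomorphic function on $\HH^\Gamma$, and its imaginary part is nonnegative. By the Julia--Carath\'eodory theorem on the diagonal,
\[
\frac{\tau_\gamma(it,\dots,it)}{it}\longrightarrow b_\gamma\in[1,\infty).
\]
Thus $\lambda_\gamma/\ell_\gamma\to2/b_\gamma$ on $X_t$. We claim that some $b_\gamma$ equals $1$. Suppose not. In the rest of this step constants may depend on $Z$.

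Consider limits of the developing maps $f_t$, normalized at arbitrary base points in the universal cover of $X_t$. If the base points stay within bounded distance of the geodesic $\gamma$, then by Lemma~\ref{l:cyl} the limit is $w\mapsto w^{2/b_\gamma}$ on the upper half-plane. Its image is a sector of angle less than $2\pi$, so it has a quasiconformal extension to the sphere.

If the base points go far from all the geodesics in $\Gamma$, the limit has Schwarzian derivative of norm at most $1/4$. Indeed, on compact parts of $Z$ away from the nodes this is Step 2. Deep in a cylinder, \eqref{e:collar} bounds the hyperbolic norm of $\phi_t$ by $Cy^2(t^{-2}+e^{-2\pi y})$. This tends to zero when $y\to\infty$ and $y/t\to0$. So these limits also have quasiconformal extensions, and in all cases the dilatation is bounded by a single number $K$.

Identify the universal cover with a round disk, and let $\hat x$ be the nearest point projection of $x$ to the plane in $\HH^3$ spanning the disk. For a developing map $f$, let $E_f(x)\in\HH^3$ be the image of $\hat x$ under the M\"obius transformation osculating $f$ at $x$. The map $E_f$ is equivariant and depends continuously on $f$. If $f$ extends to a $K$-quasiconformal homeomorphism, then $E_f$ is a quasi-isometric embedding, with constants depending only on $K$. To see this, extend $f$ further to a quasi-isometry of $\HH^3$. By compactness of normalized $K$-quasiconformal maps, it sends $\hat x$ to within a bounded distance of $E_f(x)$.

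It follows that, for any radius and all large $t$ in our sequence, $E_{f_t}$ is a quasi-isometric embedding on every ball of that radius, with fixed constants. Local quasi-geodesics in $\HH^3$ are global ones. So every closed geodesic $\alpha$ satisfies
\[
\ell_N(\alpha)\ge c\,\ell_{X_t}(\alpha),
\]
where $\ell_N$ is the translation length in the 3-manifold and $c$ does not depend on $t$. In case (a) this fails for a meridian. In case (b) it fails for a curve crossing $\Gamma$, since $\ell_{X_t}(\alpha)\to\infty$ while $\ell_N(\alpha)\le2\ell_Y(\alpha)$ by Bers' inequality. The claim follows.

\subsection{Opening the node}
Choose $\gamma$ with $b_\gamma=1$. Let $s_\gamma=1$, and let $s_\beta=R$ for the other nodes $\beta$, where $R$ is a large multiple of $g$. The ray $its$ stays at bounded distance from the diagonal ray in $\HH^\Gamma$. By the Schwarz--Pick lemma, $\tau_\gamma-\omega_\gamma=o(t)$ along it as well. So on $X(its)$ we have
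\[
\lambda_\gamma\sim\frac{2\pi}t,\qquad \ell_\gamma\sim\frac\pi t,\qquad
|\lambda_\beta|,\ \ell_\beta\le\frac{2\pi}{Rt}.
\]
Apply \eqref{e:stretch} and \eqref{e:collar} on the middle circle of each cylinder. For large $t$,
\[
\frac{dV_R}{dt}
=\frac14\sum_{\alpha\in\Gamma}s_\alpha\re(\lambda_\alpha^2-\ell_\alpha^2)+o(t^{-2})
=\frac{\pi^2}{t^2}\Bigl(\frac34+O(g/R)+o(1)\Bigr)\ge\frac1{t^2}.
\]

To bound the speed, stretch the middle third of each cylinder. On the cylinder at $\alpha$, the Beltrami differential has size $O(1/t)$ on a set of area $O(1/(ts_\alpha))$. The speed is therefore at most $C(1+g/R)t^{-2}\le Ct^{-2}$, with $C$ absolute. Integrating from $t$ to infinity gives
\[
V_R(z)-V_R(X(its))\ge\frac1t,\qquad d(z,X(its))\le\frac Ct .
\]
For $\eta<1/C$ this contradicts \eqref{e:ekeland}. The size of $t$ depends on $Z$, but it has cancelled. This proves Theorem~\ref{t:descent}.\qed

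\section{Upper bounds}\label{s:upper}

\subsection{Translation distance}

\begin{theorem}\label{t:brock}
There is an absolute constant $C$ such that $d_{\WP}(X,Y)\le C(V_C(X,Y)+g)$ for all $X,Y\in\T$, and $\|\psi\|_{\WP}\le C\vol(M_\psi)$ for every pseudo-Anosov map $\psi$.
\end{theorem}

\begin{proof}
The first inequality combines Theorem~\ref{t:descent}(b) with Proposition~\ref{p:wp}. Apply it to $\psi^{-k}X$ and $\psi^kX$, and divide by $2k$. The left side tends to $\|\psi\|_{\WP}=\inf_Xd_{\WP}(X,\psi X)$, because $\overline\T$ is CAT(0). On the right, $V_C(\psi^{-k}X,\psi^kX)/2k$ tends to $\vol(M_\psi)$ by \cite{BB,KM}.
\end{proof}

\begin{cor}\label{c:pants}
There is a polynomial $p$ such that every pseudo-Anosov map $\psi$ moves some pants decomposition a distance at most $p(g)\vol(M_\psi)$ in the pants graph.
\end{cor}

\begin{proof}
By the theorem, some $X$ has $d_1(X,\psi X)\le C\sqrt g\vol(M_\psi)$. Apply Proposition~\ref{p:pants} with $P_{\psi X}=\psi P_X$. The additive term is absorbed because volumes of hyperbolic 3-manifolds are bounded below.
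\end{proof}

\begin{remark}\label{r:sharp}
Let $\sigma$ be a fixed pseudo-Anosov map of a one-holed torus in $S$, extended by the identity. It translates a geodesic in the stratum where this torus is pinched off. The Weil--Petersson and $L^1$ lengths of a period do not depend on $g$. Hence $d_{\WP}(X,\sigma^kX)\ge ck$. On the other hand $V_C(X,\sigma^kX)\le Ck+C_X$, by (V3) and the fact that $V_R$ is $C$-Lipschitz for $d_1$. So the best coefficient of $V_C$ in Theorem~\ref{t:brock} lies between two positive constants in every genus.
\end{remark}

\subsection{Triangulating the handlebody}

\begin{prop}\label{p:upper}
$G_{\mathrm{hb}}(n)\le Cn\log n$ for $n\ge2$.
\end{prop}

\begin{proof}
Let the surface have genus $g$ and $v$ vertices; both are $O(n)$. A chain of $g$ standard solid tori gives a handlebody with $O(g+v)$ tetrahedra and $v$ boundary vertices. Up to homeomorphism, any two triangulations with these parameters differ by $O(g\log(g+1)+v\log(v+1))$ flips \cite{DP}. Each flip is realized by layering one tetrahedron onto the boundary.
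\end{proof}

\section{Cutting along meridians}\label{s:cut}

Let $N$ now be a disjoint union of handlebodies of genus at least two, with conformal boundary $X$. Volumes are summed over components. Very short meridians make $V_R$ very negative, and we keep track of them by
\[
\Lambda(X)=\sum_{\alpha}\bigl(m(\ell_\alpha)-m(\eps)\bigr),
\]
where $\alpha$ runs over the meridians shorter than $\eps$.

\begin{definition}
Suppose some meridian has length at most $2\eps$. To \emph{cut} $X$, choose such a meridian $\gamma$, taking a separating one if there is any. Remove $A_\gamma$ and attach two rotationally symmetric disks, the \emph{caps}, so that $h$ extends to a smooth metric $\rho$ of curvature at least $-1$. We take the caps from a fixed compact family. The resulting surface $X^*$ bounds the manifold $N^*$ obtained by cutting $N$ along a disk. Discarding the torus components of $X^*$ leaves a surface $X'$.
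\end{definition}

\subsection{The change of metric}
Write $\rho=e^{2u}h'$, where $h'$ is hyperbolic on $X'$ and flat on the tori. On $X'$ let $\nu=dA_\rho-dA_{h'}$.

\begin{lemma}\label{l:factor}
On $X'$ we have $u\ge0$ and $\nu(X')\le C$. If an embedded $h'$-ball $B(x,r)\subset X'$ misses the caps, then $u(x)\le C_r\,\nu(B(x,r))$. On all of $X^*$ we have $\int|\nabla u|^2\,dA\le C$.
\end{lemma}

\begin{proof}
On $X'$,
\begin{equation}\label{e:liouville}
\Delta u\,dA=\nu-(\kappa_\rho+1)\,dA_\rho .
\end{equation}
The last measure is nonnegative, is supported in the caps, and has bounded mass. The maximum principle gives $u\ge0$, and integration gives $\nu(X')\le C$. Away from the caps $u$ is subharmonic, and $2u\,dA_{h'}\le\nu$. This gives the pointwise bound.

No closed geodesic $\alpha\ne\gamma$ of length at most $2\eps$ becomes null-homotopic in $X^*$. For if it did, it would bound a disk containing both caps. Then $\alpha$ would be a separating meridian and $\gamma$ a nonseparating one, contrary to our choice. So the universal cover of $(X^*,\rho)$ has bounded geometry and injectivity radius at least $c$. Koebe's distortion theorem, applied to its uniformizing map in isothermal charts, gives $|\nabla u|_\rho\le C$.

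A torus component has bounded $\rho$-area by Gauss--Bonnet, so the energy there is bounded. On $X'$ the set $\{u\ge1\}$ has $\rho$-area at most $2\nu(X')$. Finally, multiplying \eqref{e:liouville} by $\min(u,1)$ and integrating bounds the energy on $\{u<1\}$.
\end{proof}

We need one more observation. Each cap is surrounded by an annulus of modulus at least $c$, namely the rest of the standard collar. Consider a cylinder of circumference $1$ in $X^*$ with essential core. Any of its circles that meets the cap must cross this annulus. By the length--area inequality,
\begin{equation}\label{e:cap}
\text{the circles meeting a cap have total height at most $C$.}
\end{equation}

\subsection{The change of volume}

\begin{prop}\label{p:cut}
There are constants $C_0,C$ such that $\Phi=V_R+C_0\Lambda$ satisfies $\Phi(X')\le\Phi(X)+C$ for every cut.
\end{prop}

\begin{proof}
Let $\Lambda_0$ be the contribution to $\Lambda(X)$ of $\gamma$ and of the meridians in the discarded tori. It suffices to prove
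\[
V_R(X')\le V_R(X)+C(\Lambda_0+1),\qquad \Lambda(X')\le\Lambda(X)-\Lambda_0+C.
\]
Put $T_0=m(\ell_\gamma)$, so that $T_0\le\Lambda_0+C$.

\medskip\noindent\textbf{Step 1.}
Change $h$ conformally inside $A_\gamma$ to a metric of bounded geometry that is flat, with circumference $1$, where $y\ge1$. The logarithm of the conformal factor is $\log(y+1)+O(1)$, with flat gradient $O(1/(y+1))$. The hyperbolic area density is $O((y+1)^{-2})$. By (V1), $W$ changes by $O(1)$.

Now lengthen the cylinder to height $T$, and call the metric $\rho_T$. By \eqref{e:stretch} and Lemma~\ref{l:cyl}, $dW/dT=-\pi^2+O(e^{-\pi T})$. So
\[
W(N,\rho_T)=V_R(X)-\pi^2(T-T_0)+O(1).
\]
Cut the long cylinder in the middle and close the two ends with fixed rotationally symmetric disks. This gives a conformal metric $\rho_T^*$ on $X^*$. On the two half-cylinders, the logarithm of its conformal factor relative to $\rho$ has flat slope $2\pi+O(e^{-cy})$. So (V1) gives
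\[
W(N^*,\rho^*_T)=W(N^*,\rho)-\pi^2T+O(1).
\]

\medskip\noindent\textbf{Step 2.}
We claim that, for fixed $X$, the difference $W(N,\rho_T)-W(N^*,\rho_T^*)$ converges to an absolute constant as $T\to\infty$.

Choose projective coordinates $w,w'$ of $N^*$ at the centers of the caps, agreeing to first order with the rotationally symmetric holomorphic coordinates. Remove the half-spaces over the tiny round disks that correspond to the middle of the cylinder, and glue by $ww'=\text{const}$. By Klein combination this is a convex cocompact structure on $N$. Its boundary has a conformal metric that equals $\rho_T^*$ outside a middle portion of bounded height, and differs there from the flat cylinder by $o(1)$ in $C^\infty$. Replacing this metric by $\rho_T$ changes $W$ by $o(1)$, by (V2), since the Schwarzian derivative is bounded on that portion.

Fix an Epstein parameter that works for all large $T$. The convex sets for the glued structure and for $(N^*,\rho_T^*)$ agree outside compact pieces lying over the middle portions. These pieces converge to the corresponding pieces for the flat cylinder $\CC^*$ and its capped halves. Thus the difference of the two values of $W$ has the same limit as when a flat solid torus is cut into a ball. That limit does not depend on $X$ or on the Epstein parameter, which proves the claim. Together with Step 1 it gives
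\[
W(N^*,\rho)\le V_R(X)+\pi^2T_0+C.
\]

\medskip\noindent\textbf{Step 3.}
By (V1) and Lemma~\ref{l:factor}, $W(N^*,h')\le W(N^*,\rho)+C$. By \eqref{e:torus}, a flat torus contributes $-\pi^2T'$, where $T'$ is its height when the meridian has length $1$. By \eqref{e:cap}, all but a bounded part of this height is an annulus in $X$ around a meridian. So $T'\le\Lambda_0+C$. This proves the first inequality.

\medskip\noindent\textbf{Step 4.}
Let $\alpha'$ be a meridian on $X'$ shorter than $\eps$, and let $\nu_{\alpha'}$ be the $\nu$-mass of its standard collar. These masses have bounded sum. Apart from boundedly many exceptions, $\nu_{\alpha'}$ is small and the collar misses the caps.

In that case, Lemma~\ref{l:factor} and elliptic estimates show that $h$ and $h'$ differ by $O(\nu_{\alpha'})$ in $C^3$ near $\partial A_{\alpha'}$. So the boundary of the collar $A_\alpha$ of the same curve in $X$ lies within $O(\nu_{\alpha'})$ of $\partial A_{\alpha'}$. Hence $m(\ell_{\alpha'})\le m(\ell_\alpha)+C\nu_{\alpha'}$.

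In an exceptional case, \eqref{e:cap} shows that $A_{\alpha'}$ consists, up to bounded height, of at most three cylinders lying in $X$. Their cores are meridians of $X$ not counted in $\Lambda_0$. So the contribution of $\alpha'$ exceeds theirs by at most $C$.

Different curves $\alpha'$ use different meridians of $X$. Summing proves the second inequality.
\end{proof}

\begin{cor}\label{c:process}
Let $X$ be connected of genus $g$, with a Schottky filling in which no meridian is shorter than $\eps$. Then $X$ can be reduced to the empty surface by $g-1$ cuts, interspersed with paths of total length
\[
L\le C\bigl(\max(V_R(X),0)+g\bigr).
\]
\end{cor}

\begin{proof}
Cut whenever possible, and otherwise apply Theorem~\ref{t:descent}(a) to a component. Each cut lowers $\sum(g_i-1)$ by one, where the $g_i$ are the genera of the components. Since $\Lambda=0$ at both ends of each path, a path of length $l$ lowers $\Phi$ by at least $(l-1)/C$. A cut raises $\Phi$ by at most $C$. Finally, $\Phi$ starts at $V_R(X)$ and ends at zero.
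\end{proof}

\section{Lower bounds}\label{s:lower}

\subsection{Counting graphs}
Fix $D$ and consider finite graphs of valence at most $D$. A \emph{move} adds a vertex, adds an edge, deletes a leaf together with its edge, or deletes an edge that lies on a cycle of length at most $D$.

\begin{lemma}\label{l:count}
Let $r\ge g$. Up to isomorphism, at most $C_D^{\,r}g^g$ graphs can be turned, by at most $r$ moves, into a connected graph with at most $r$ vertices and first Betti number at most $g$.
\end{lemma}

\begin{proof}
The final graph is a tree with at most $g$ extra edges. The number of these is at most $r4^r(er^2/g)^g$. Since $(r/g)^{2g}\le e^{2r}$, this is at most $C^rg^g$.

The inverse of each move rewrites a connected subgraph of bounded size, so the inverse moves are the productions of a finite graph grammar. By \cite[Theorem 2.3]{STT}, the number of graphs derivable in such a grammar from a given graph with $r$ vertices, in at most $r$ steps, is at most exponential in $r$.
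\end{proof}

\subsection{From surfaces to graphs}
We use a metric in which thin collars have bounded diameter. Let $\delta=\eps/10$. Fix a nondecreasing Lipschitz function $\xi$ that vanishes on $[0,\delta]$ and equals a large constant on $[2\delta,\infty)$. Let $\hat d$ be the path pseudometric with length element $\xi(\iota)\,ds$. We choose the constant so that $X_0$ has $\hat d$-injectivity radius at least $20$.

On any closed hyperbolic surface, $\hat d$-balls of radius $1/4$ have area at least $c$, and those of radius $R$ have area at most $C_R$. So a $\frac12$-separated set has boundedly many points in each $R$-ball.

Consider the process of Corollary~\ref{c:process}, and divide its paths into very short pieces. A \emph{step} is one such piece or one cut. Its \emph{cost} is the length of the piece, or $1$ for a cut. We keep each discarded torus as an isolated point.

Each step comes with a map $f$ from the old space to the new one. For a piece of path, $f$ is the identity. For a cut, $f$ is the inclusion outside $A_\gamma$, sends the two halves of $A_\gamma$ to the centers of the caps, and collapses each discarded torus to its point.

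\begin{lemma}\label{l:distortion}
For each step there is a function $\theta\ge0$ on the old space with the following properties. Write $\hat d'$ for the new pseudometric.
\begin{enumerate}
\item The sum of $\theta$ over any $\frac12$-separated set is at most $C$ times the cost.
\item If $\theta(x)<1$, then $\min(\hat d(x,y),10)$ and $\min(\hat d'(fx,fy),10)$ differ by at most $\theta(x)$, for all $y$.
\item If $\hat d(x,y)\le10$, then either $\hat d'(fx,fy)\le C$, or the step is a cut and both $fx$ and $fy$ are within $C$ of $f(A_\gamma)$.
\end{enumerate}
\end{lemma}

\begin{proof}
A shortest path of bounded $\hat d$-length can be chosen to have bounded hyperbolic length in $\{\iota\ge\delta/2\}$. So for (2) it is enough to bound the change of the length element on a ball of large fixed radius $R$.

For a piece of path, put $\theta(x)=C\iint_B|\mu_t|\,dA\,dt$, where $B$ is the $R$-ball about $x$ at the start. Then \eqref{e:local} gives (2) and (3). The bounded overlap of the balls gives (1).

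For a cut, $h'\le h$ outside $A_\gamma$. Short curves other than $\gamma$ stay essential, as in the proof of Lemma~\ref{l:factor}, so $\xi(\iota)$ does not increase. Thus $f$ does not increase the length of paths avoiding $A_\gamma$, which gives (3).

Put $\theta(x)=1$ if $fx$ is within $R$ of $f(A_\gamma)$. Otherwise let $\theta(x)$ be a large constant times the $\nu$-mass of the $R$-ball about $fx$. The pointwise bound of Lemma~\ref{l:factor}, used on the $\delta/4$-thick part of $h'$, gives (2). Since $\nu(X')\le C$, the preimage under $f$ of a ball of bounded radius has bounded area. So the balls about the images of a $\frac12$-separated set have bounded overlap, which gives (1).
\end{proof}

A \emph{net} is a maximal $1$-separated set. Its \emph{net graph} joins two points when their distance is at most $5$.

\begin{prop}\label{p:moves}
There is a constant $D$ such that, in the setting of Corollary~\ref{c:process}, any net graph of $X$ can be turned by $C(L+g)$ moves into a connected graph with first Betti number at most $g$.
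\end{prop}

\begin{proof}
We carry a finite set of points through the process. Each point has an \emph{age}, initially zero, which grows by $\theta$ at each step. After each step, retire the points of age at least $1/4$. Then add new points one at a time, each at distance at least $1$ from all active points, for as long as this is possible. Join each new point to all active points within distance $5$.

By Lemma~\ref{l:distortion}(2), the truncated distance between two active points has changed by less than $1/4$ since the younger one appeared. So active points are $\frac34$-separated, those within distance $4$ are joined, and joined points are within distance $6$. They are also $1$-dense. Hence two active points at bounded distance are connected by a boundedly long path of edges.

By Lemma~\ref{l:distortion}(1), at most $C(L+g)$ points are ever retired. The first and last sets have $O(g)$ points, so at most $C(L+g)$ points ever appear.

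We also keep \emph{memory} vertices and edges, with at most one memory edge at each active point. At a cut, choose an active point near the image of each half of $A_\gamma$, and join them by a new memory path of length three.

To remove a retired point $x$, first join it to an active point $x'$ within distance $1$ of $fx$. Do this for all points retired in the step. By Lemma~\ref{l:distortion}(3), each old net edge at $x$ now lies on a cycle of bounded length that uses no other old edge at a retired point. This cycle may use the new memory path. So we can delete the old net edges at $x$. Move the memory edge at $x$, if there is one, to $x'$; this takes one addition and one deletion. Then delete the leaf $x$.

If several memory edges now meet at an active point, attach a new memory vertex to that point and move them there. Only boundedly many retired points map near any given point, so all valences stay bounded. We have used boundedly many moves for each point and each cut.

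Consider the graph obtained by collapsing each component of the active graph to a vertex. It is always connected. Its first Betti number goes up by one at each nonseparating cut, and is unchanged otherwise. At the end every component of the active graph is already a single vertex. There are $g-1$ cuts, so the proposition follows.
\end{proof}

\subsection{Schottky fillings and triangulations}

\begin{theorem}\label{t:schottky}
For $V\ge0$, at most $C^{V+g}g^g$ connected covers of $X_0$ of genus $g$ have a Schottky filling with $V_R\le V$. Consequently there is $c>0$ such that, for large $g$, all but a fraction $g^{-g/2}$ of these covers have $V_R\ge cg\log g$ for every Schottky filling.
\end{theorem}

\begin{proof}
Fix a net graph on $X_0$. Its preimage in a cover $X$ is a net graph with $O(g)$ vertices. The cover is determined by this graph together with the images of its vertices in $X_0$. So each abstract graph comes from at most $C^g$ covers. No cover has a closed geodesic shorter than $\eps$. The first claim now follows from Corollary~\ref{c:process}, Proposition~\ref{p:moves} and Lemma~\ref{l:count}.

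A cover of genus $g$ has degree $k=g-1$. There are $k!(k-1)!$ pairs $(a,b)$ of permutations of $k$ letters in which $a$ is a $k$-cycle. By the Cauchy--Schwarz inequality, at least $k!((k-1)!)^2$ ordered pairs of such pairs have equal commutators. Each defines a transitive action of $\pi_1X_0$, and each isomorphism class of cover arises at most $k!$ times. So there are at least
\[
((g-2)!)^2\ge C^{-g}g^{2g}
\]
connected covers. Take $V=cg\log g$ with $c$ small.
\end{proof}

\begin{theorem}\label{t:lower}
$G_{\mathrm{hb}}(n)\ge cn\log n$ for $n\ge2$.
\end{theorem}

\begin{proof}
Fix a geodesic triangulation of $X_0$. Lift it to a cover $X$ of large genus $g$ that satisfies the conclusion of Theorem~\ref{t:schottky}. It has bounded valence, and its number of triangles is a fixed multiple of $g-1$.

Suppose it is the boundary of a handlebody $N$ with $q$ tetrahedra. Give $N$ the hyperbolic structure with conformal boundary $X$, and identify it with the convex set $B$ of Lemma~\ref{l:bounded}. Straighten all the simplices. Each straight tetrahedron has volume less than $2$. The boundary triangles are uniformly Lipschitz, so each sweeps out a bounded volume during the geodesic homotopy. By Stokes' theorem, $\vol(B)\le2q+Cg$. Therefore
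\[
cg\log g\le V_R(X)\le2q+Cg.
\]
This proves the bound for large $n$, since $G_{\mathrm{hb}}$ is nondecreasing. Decreasing $c$ covers the remaining values.
\end{proof}

\end{document}
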